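\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\newtheorem*{MTh}{Main Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem*{Cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rm}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ring}{\Bbbk}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Free loop space and closed geodesics]{Free loop space, universal covers and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
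We show that the contractible loops in a finite complex form a space of finite type over a prime field exactly when the universal cover has finite-dimensional homology. Together with cochain models for free loop spaces, this gives infinitely many closed geodesics for every Riemannian or Finsler metric on a closed non-aspherical manifold whose fundamental group has infinitely many conjugacy classes.
\end{abstract}

\maketitle

\section{Introduction}
Much of the interest in the cohomology of the free loop space $LX$ comes from the closed geodesic problem: does every closed Riemannian manifold of dimension at least two have infinitely many geometrically distinct closed geodesics? This cohomology is described by Jones' isomorphism $H^*(LX)\cong HH_*(S^*(X))$ \cite{Jones}. Ungheretti \cite{Ung} completed its proof and made its hypotheses explicit: $X$ should be simply connected and of finite type over a field.

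For a manifold $M$ with infinite fundamental group, the first hypothesis fails for $M$ and the second usually fails for the universal cover $\tM$. The closed geodesic problem is open for such manifolds, even if $\pi_1M$ has infinitely many conjugacy classes. Every nontrivial class contains a shortest closed geodesic, but these might all be iterates of finitely many. Bangert and Hingston \cite{BH} overcame this for $\pi_1M\cong\Z$ by using a higher homotopy group. Extensions of their method have needed assumptions on $\pi_1M$ or on its action on that group. We remove these assumptions by showing that if $\tM$ is not of finite type, this failure itself produces closed geodesics.

\begin{MTh}
Let $M$ be a closed connected manifold with any Riemannian or Finsler metric.
\begin{enumerate}
\item If $M$ is not aspherical and $\pi_1M$ has infinitely many conjugacy classes, then $M$ has infinitely many geometrically distinct closed geodesics.
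\item If $H_*(\tM;\ring)$ is infinite-dimensional for some field $\ring$, then $M$ has infinitely many geometrically distinct contractible closed geodesics. In fact, for infinitely many $i$ there are arbitrarily long contractible closed geodesics of Morse index $i$.
\end{enumerate}
\end{MTh}

The topological result behind both parts is Proposition~\ref{prop:finite}. For a finite complex $X$, it implies that if the space of contractible loops has finitely many cells in each large dimension, then $\tX$ has finite-dimensional homology over every field. Nothing is assumed about $\pi_1X$. The cochain models then become available for $\tX$, and over a finite field they allow us to compare different components of $LX$.

\begin{Cor*}\leavevmode
\begin{enumerate}
\item Let $\pi$ be a group such that, for some field $\ring$, the total dimension of $H^*(\pi;\ring\pi)$ is not $1$. Then every closed Finsler manifold with fundamental group $\pi$ has infinitely many geometrically distinct contractible closed geodesics.
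\item On every closed non-aspherical manifold, a $C^4$-generic Riemannian metric has infinitely many geometrically distinct closed geodesics.
\end{enumerate}
\end{Cor*}

The first statement applies to all groups with infinitely many ends, to $\mathrm{SL}_n(\Z)$ for $n\geq2$ \cite{BS}, and to Thompson's group $F$ \cite{BrG}.

\begin{Rm}
For infinite fundamental groups, two cases of the closed geodesic problem are not settled here. One is that of aspherical manifolds. In the other, $\pi=\pi_1M$ has finitely many conjugacy classes and $H^*(\pi;\ring\pi)$ is one-dimensional for every field. We know of no infinite finitely presented group with finitely many conjugacy classes. For finite groups the conclusion of part (1) fails, by Katok's Finsler metrics on spheres \cite{Ziller}.
\end{Rm}

Part (1) is elementary unless $\pi_1M$ is covered by the conjugates of finitely many cyclic subgroups. Finitely generated groups of this kind can be far from cyclic \cite{Osin}, and the finitely presented ones are not understood. Infinite solvable groups were treated by Taimanov \cite{Tai}; see \cite{RT} for further references.

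The closest earlier work is that of Shelukhin and Zhang \cite{SZ}. Assuming that some $\pi_mM$ with $m\geq 2$ has nonzero invariants or coinvariants, they prove part (1) for bumpy metrics, as well as the generic statement of the Corollary. They reach all Riemannian metrics under a homological condition. Contreras and Mazzucchelli \cite{CM} treat generic metrics when $b_1(M)>0$. Contractible closed geodesics of index zero are known to exist in abundance when the word problem of $\pi_1M$ is hard, by an idea of Gromov developed in \cite{Nab}.

For simply connected manifolds, the classical results are those of Gromoll and Meyer \cite{GM} and of Vigu\'e-Poirrier and Sullivan \cite{VS}; see \cite{JM} for finite coefficients. Riemannian spheres, three-manifolds and compact rank one symmetric spaces are the subject of the recent preprints \cite{OAI,CDZ}, which we do not use.

\subsection{Conventions}\label{sec:conv}
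Throughout, $X$ is a connected finite simplicial complex of dimension $d$ with fundamental group $\pi$, and
\[Y=L\tX .\]
The group $\pi$ acts freely on $Y$, and $Y$ is a covering space of the component $L_0X=Y/\pi$ of contractible loops. We write $Y_s\subset Y$ for the loops that start in the $s$-skeleton of $\tX$, and $\psi_m$ for the map that traverses a loop $m$ times.

Singular chains and cochains are denoted by $S_*$ and $S^*$. Coefficients lie in a field $\ring$ unless indicated, and tensor products carry the diagonal action. For a bounded complex $N$ of $\ring\pi$-modules, $H^*_\pi(Y;N)$ is the cohomology of $\Hom_{\ring\pi}(S_*Y,N)$. The Alexander--Whitney map gives associative products
\[H^*_\pi(Y;N)\otimes H^*_\pi(Y;N')\to H^*_\pi(Y;N\otimes N'),\]
natural in $N$ and $N'$.

Pulling back along the evaluation $Y\times S^1\to\tX$ and taking the slant product with $[S^1]$ defines
\[\tau\colon H^{n+1}(\tX)\to H^n(Y),\]
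and likewise for $H^*_\pi$. This map commutes with Steenrod squares and powers, and $\psi_m^*\tau=m\tau$. For $z\in H_n(\Omega\tX)$ we have $\langle\tau x,z\rangle=\langle x,\sigma z\rangle$, where $\sigma$ is the homology suspension. On $\Omega\tX$ the class $\tau x$ is represented by a loop map, so it is primitive.

Rationally, $H_*(\Omega\tX;\Q)$ is the enveloping algebra of its Lie algebra of primitives $\mathfrak g$ \cite{MM}. Symmetrization identifies it as a coalgebra with the graded symmetric coalgebra $\Sym\mathfrak g$. The suspension $\sigma$ vanishes on $\Sym^r\mathfrak g$ for $r\geq2$, and $\psi_2$ acts on $\Sym^r\mathfrak g$ as $2^r$.

\subsection{Morse theory of the energy}
We recall the two geometric facts that we need; see \cite{Milnor,GM} and, for Finsler metrics, \cite{Rad04}. The first is due to Bott \cite{Bott}: the indices of the iterates $c^m$ of a closed geodesic either all vanish or tend to infinity. The second is the following standard cell structure.

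\begin{Lem}\label{lem:morse}
Let $M$ be a closed Finsler manifold of dimension $d$, and let $\Lambda$ be a union of components of $LM$. Then $\Lambda$ is homotopy equivalent to a CW complex with the following property. If $n\geq 2d$ and the closed geodesics in $\Lambda$ with index in $[n-2d+1,n]$ have bounded length, then there are finitely many $n$-cells.
\end{Lem}
\begin{proof}
Each sublevel set of the energy deformation retracts onto a compact set of broken geodesics in a finite-dimensional manifold. There the energy has the same critical points, indices and nullities, and it is smooth near the nonconstant critical points. The nullity is the dimension of the space of periodic Jacobi fields, which is at most $2d-1$.

Choose regular values $a_0<a_1<\cdots$ tending to infinity, with $a_0>0$ so small that its sublevel set retracts onto the constant loops. Between $a_s$ and $a_{s+1}$, perturb the energy near its compact critical set to make it a Morse function. If the perturbation is sufficiently $C^2$-small, each new critical point has index in $[i,i+2d-1]$, where $i$ is the index of a nearby old one. So the passage from $a_s$ to $a_{s+1}$ attaches finitely many cells. An $n$-cell occurs only if this energy interval contains a closed geodesic with index in $[n-2d+1,n]$.
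\end{proof}

\section{Finiteness of the space of contractible loops}\label{sec:finite}
In this section we show that finiteness properties of $L_0X$ pass to $\tX$. Closed geodesics of index zero can contribute infinitely many cells of low dimension, so we allow for this in the definition.

\begin{Def}
Let $R$ be a commutative ring. We say that $L_0X$ is \emph{eventually of finite type over $R$} if $S_*(Y;R)$ is chain homotopy equivalent over $R\pi$ to a nonnegatively graded complex $K$ of free $R\pi$-modules with $K_n$ finitely generated for all large $n$. It is \emph{of finite type over $R$} if every $K_n$ can be taken finitely generated.
\end{Def}

A CW structure with finitely many cells in each large dimension makes $L_0X$ eventually of finite type over every ring.

\begin{Prop}\label{prop:finite}
For $\ring=\Q$ or $\F_p$, the following are equivalent:
\begin{enumerate}
\item $H_*(\tX;\ring)$ is finite-dimensional.
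\item $L_0X$ is of finite type over $\ring$.
\item $L_0X$ is eventually of finite type over $\ring$.
\end{enumerate}
\end{Prop}

\begin{Ex}
The analogous statement over $\Z$ is false. If $X$ is the mapping torus of a degree two map of $S^3$, then $L_0X$ is equivalent to a mapping torus of $LS^3$. It is therefore of finite type, while $H_3(\tX;\Z)=\Z[1/2]$.
\end{Ex}

The idea is that $S_*Y$ is built from tensor powers of $S_*\tX$, and that these cannot all be small over $\ring\pi$. For modules over abelian groups, this phenomenon was studied by Bieri and Groves \cite{BiG}. For general $\pi$ we exploit the finite dimension of $X$.

The proof needs two constructions and three lemmas. For these, let $\ring$ be any field, and suppose that (3) holds and (1) fails. Fix $K$ as in the definition, and $n_0$ such that $K_n$ is finitely generated for $n\geq n_0-1$.

The first construction is cohomology with finite supports along orbits. For a vector space $N$, let $S^*_c(Y;N)$ consist of the $N$-valued cochains $c$ such that, for each singular simplex $e$, we have $c(ge)=0$ for all but finitely many $g\in\pi$. Call its cohomology $H^*_c(Y;N)$, and use the same notation for invariant subspaces and pairs. Since $S^*_c(Y)=S^*_c(Y;\ring)$ is an ideal in $S^*(Y)$, its cohomology $H^*_c(Y)$ is a module over the graded commutative ring $H^*(Y)$.

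If $N$ is a $\ring\pi$-module, taking the coefficient of $1\in\pi$ gives an isomorphism
\begin{equation}\label{eq:untwist}
\Hom_{\ring\pi}(S_*Y,\ring\pi\otimes N)\cong S^*_c(Y;N).
\end{equation}
Its inverse sends $c$ to the map $e\mapsto\sum_g g\otimes g\,c(g^{-1}e)$. The right-hand side does not depend on the action on $N$. Under \eqref{eq:untwist}, the product with an equivariant cochain becomes the ordinary cup product with that cochain. Giving $N$ the trivial action and replacing $S_*Y$ by $K$, we see that the natural map
\begin{equation}\label{eq:tensor}
H^n_c(Y)\otimes N\longrightarrow H^n_c(Y;N)\quad\text{is bijective for }n\geq n_0.
\end{equation}
As $\pi$ is countable, we also see that $H^n_c(Y)$ has countable dimension for $n\geq n_0$.

The second construction is a supply of cohomology classes. Let $j+1\geq2$ be the least degree in which $H_*(\tX)$ is infinite-dimensional. Let $C$ be the simplicial chain complex of $\tX$, and put
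\[V=C_{j+1}/\partial C_{j+2}\supset H_{j+1}(\tX).\]
The projection $C_{j+1}\to V$ is an equivariant cocycle. Applying $\tau$ to its class gives
\[v\in H^j_\pi(Y;V).\]
Every linear form $\lambda\in V^*$ gives a class $v_\lambda\in H^j(Y)$. It depends linearly on $\lambda$, lies in the image of $\tau$, and restricts to $\lambda\circ\sigma$ on $H_j(\Omega\tX)$.

\begin{Lem}\label{lem:products}
The map $\sigma\colon H_j(\Omega\tX)\to V$ has infinite rank. For every $r$ there are $\lambda_1,\dots,\lambda_r\in V^*$ with $v_{\lambda_1}\cdots v_{\lambda_r}\neq0$.
\end{Lem}
\begin{proof}
Consider the Serre spectral sequence of the path fibration of $\tX$. It shows that $H_b(\Omega\tX)$ is finite-dimensional for $b<j$. Hence the differentials $d^2,\dots,d^j$ leaving position $(j+1,0)$ have finite-dimensional targets. The image $E^{j+1}_{j+1,0}$ of $\sigma$ therefore has finite codimension in $H_{j+1}(\tX)$.

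Choose $z_1,\dots,z_r\in H_j(\Omega\tX)$ and $\lambda_1,\dots,\lambda_r$ with $\lambda_a(\sigma z_b)=\delta_{ab}$. Under the multiplication $(\Omega\tX)^r\to\Omega\tX$, each $v_{\lambda_a}$ pulls back to the sum of its copies on the $r$ factors. So $v_{\lambda_1}\cdots v_{\lambda_r}$ takes the value $\pm1$ on the Pontryagin product $z_1\cdots z_r$.
\end{proof}

\begin{Lem}\label{lem:alpha}
There is a class $\alpha\in H^n_c(Y)$ with $n\geq n_0$ such that, for every $r$, some product $\alpha v_{\lambda_1}\cdots v_{\lambda_r}$ is nonzero.
\end{Lem}
\begin{proof}
Suppose not. We first claim that, for any $\ring\pi$-module $N$ and any $n\geq n_0$, each class $\beta\in H^n_\pi(Y;\ring\pi\otimes N)$ is killed by a power of $v$. By \eqref{eq:untwist} and \eqref{eq:tensor}, $\beta$ is a finite sum $\sum\alpha_a\otimes y_a$ with $\alpha_a\in H^n_c(Y)$ and $y_a\in N$. Similarly,
\[\beta v^r\in H^{n+rj}_c(Y)\otimes N\otimes V^{\otimes r}.\]
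The contraction of this tensor with $\lambda_1\otimes\dots\otimes\lambda_r$ is $\sum\alpha_av_{\lambda_1}\cdots v_{\lambda_r}\otimes y_a$. For large $r$ all of these contractions vanish, which proves the claim.

Evaluation at the starting point gives an equivariant chain map $S_*Y\to S_*\tX\to C$, and so a class $q\in H^0_\pi(Y;C)$. The augmentation $C\to\ring$ sends $q$ to $1$. Let $C_{\leq s}\subset C$ be the chain complex of the $s$-skeleton. We show by descending induction on $s$ that, for some $r$ with $rj\geq n_0$, the class $qv^r$ is the image of a class
\[\gamma\in H^{rj}_\pi(Y;C_{\leq s}\otimes V^{\otimes r}).\]
This is clear for $s=d$. Given $\gamma$ for some $s\geq0$, let
\[\beta\in H^{rj+s}_\pi(Y;C_s\otimes V^{\otimes r})\]
be its image modulo $C_{\leq s-1}$. As $C_s$ is free, the claim gives $\beta v^{t}=0$ for some $t$. By the long exact sequence, $\gamma v^{t}$ comes from a class with coefficients in $C_{\leq s-1}\otimes V^{\otimes(r+t)}$. This completes the inductive step.

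For $s=-1$ we get $qv^r=0$. Applying the augmentation gives $v^r=0$. Then every product $v_{\lambda_1}\cdots v_{\lambda_r}$ vanishes, contrary to Lemma~\ref{lem:products}.
\end{proof}

This will suffice when the classes $v_\lambda$ are nilpotent. The remaining case needs the next lemma. A sequence of ring elements is called \emph{regular} on a module if each one acts injectively on the quotient by its predecessors.

\begin{Lem}\label{lem:regular}
Let $\ring=\CC$ and let $j$ be even. There is a subspace $E\subset V^*$ of uncountable dimension such that, for all linearly independent $\lambda_1,\dots,\lambda_r\in E$ and all $s$, the sequence $v_{\lambda_1},\dots,v_{\lambda_r}$ is regular on $H^*_c(Y_s,Y_{s-1})$.
\end{Lem}
\begin{proof}
We have $V=V_\Q\otimes\CC$, where $V_\Q$ is the corresponding $\Q\pi$-module and has countable dimension. Choose uncountably many forms $\mu_t\in V^*$ whose values on a basis of $V_\Q$ are, taken all together, algebraically independent over $\Q$. Let $E$ be their span.

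For distinct $t_1,\dots,t_m$ and linearly independent $w_1,\dots,w_m\in V_\Q$, the determinant $\det(\mu_{t_a}(w_b))$ is a nonzero rational polynomial in these values. It is therefore nonzero. So the $\mu_t$ are linearly independent, and we obtain the following property.
\begin{enumerate}
\item[$(\star)$] For linearly independent $\lambda_1,\dots,\lambda_r\in E$, there is an $m$ such that they remain linearly independent on $W\otimes\CC$ for every subspace $W\subset V_\Q$ of dimension at least $m$.
\end{enumerate}

Trivialize the fibration $Y\to\tX$ over one lift of each $s$-simplex of $X$, and translate by $\pi$. This identifies the $H^*(Y)$-module $H^*_c(Y_s,Y_{s-1})$ with a finite sum of shifted copies of
\[B=H^*_c(\pi\times\Omega\tX)=\Hom_\Q(\Sym\mathfrak g,\CC\pi).\]
Here $\pi\times\Omega\tX$ maps to $Y$ by $(g,\gamma)\mapsto g\gamma$. Since $\tX$ is a countable complex, $\mathfrak g$ is the union of an increasing sequence of finite-dimensional graded subspaces $\mathfrak g(a)$. The graded dual $R(a)=\Hom_\Q(\Sym\mathfrak g(a),\CC)$ is a free graded commutative algebra, and in each degree
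\[B=\varprojlim_a B(a),\qquad B(a)=\bigoplus_{g\in\pi}R(a).\]
The maps in this tower are surjective.

On the summand indexed by $g$, the class $v_\lambda$ acts as multiplication by the linear form $\lambda\circ g\circ\sigma$ on $\mathfrak g(a)_j$. By Lemma~\ref{lem:products}, the dimension of $\sigma(\mathfrak g(a)_j)$ tends to infinity. Apply $(\star)$ to the subspaces $g\sigma(\mathfrak g(a)_j)$. For large $a$, and for all $g$ at once, the forms $\lambda_i\circ g\circ\sigma$ are then linearly independent polynomial generators of $R(a)$. So the sequence is regular on $B(a)$.

Writing $B_i(a)=B(a)/(v_{\lambda_1},\dots,v_{\lambda_i})B(a)$, we have exact sequences
\[0\to B_{i-1}(a)\xrightarrow{v_{\lambda_i}}B_{i-1}(a)\to B_i(a)\to0\]
for large $a$. These are towers of surjections, so the sequences remain exact in the limit. By induction on $i$, the sequence is regular on $B$.
\end{proof}

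\begin{proof}[Proof of Proposition~\ref{prop:finite}]
If (1) holds, then $H_*(\Omega\tX)$ is finite-dimensional in each degree. Each $S_*(Y_s,Y_{s-1})$ is equivalent to a finite sum of copies of $\ring\pi\otimes H_{*-s}(\Omega\tX)$. Taking iterated mapping cones gives (2), and (2) clearly implies (3). Suppose now that (3) holds and (1) fails.

\emph{Case 1: $\ring=\F_p$ or $j$ is odd.} Every $v_\lambda$ is nilpotent. Indeed, if $j$ is odd and the characteristic is not two, its square vanishes. Otherwise write $v_\lambda=\tau x$. Then $v_\lambda^{p^h}=\theta\tau x=\tau\theta x$ for a composite $\theta$ of Steenrod squares or powers, and $\theta x=0$ as soon as its degree exceeds $d$.

Take $\alpha$ as in Lemma~\ref{lem:alpha}. By \eqref{eq:tensor}, $\alpha v$ is a finite sum $\sum\beta_a\otimes w_a$ with $w_a\in V$. Thus $\alpha v_\lambda=\sum\lambda(w_a)\beta_a$, and the forms $\lambda$ with $\alpha v_\lambda=0$ make up a subspace of finite codimension in $V^*$. Let $\mu_1,\dots,\mu_m$ span a complement. By graded commutativity, $\alpha v_{\lambda_1}\cdots v_{\lambda_r}$ is $\alpha$ times a linear combination of monomials of length $r$ in $v_{\mu_1},\dots,v_{\mu_m}$. All these monomials vanish for large $r$, contradicting the choice of $\alpha$.

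\emph{Case 2: $\ring=\Q$ and $j$ is even.} Extend scalars to $\CC$. We use a depth argument for filtered differential modules, in the spirit of \cite{ABI}. Let $\mathcal A$ be the commutative differential graded algebra of complex polynomial forms on the singular complex of $Y$ \cite[\S10]{FHT}. Let $D_0\subset\mathcal A$ be the ideal of forms that vanish on all but finitely many translates of each simplex. These are the forms on $L_0X$ with values in the local system $\CC\pi$. So $H^*(D_0)=H^*_c(Y)$ as an $H^*(Y)$-module, by the de Rham theorem with local coefficients.

The forms vanishing on $Y_{s-1}$ give a filtration by ideals
\[D_0=F^0\supset F^1\supset\dots\supset F^{d+1}=0,\qquad H^*(F^s/F^{s+1})=H^*_c(Y_s,Y_{s-1}).\]
By Lemma~\ref{lem:alpha}, there is a nonzero $\alpha_0\in H^n(D_0)$ with $n\geq n_0$. We inductively construct linearly independent forms $\lambda_i\in E$, filtered differential $\mathcal A$-modules $D_i$, and classes $\alpha_i\in H^{n+i(j-1)}(D_i)$. At each stage, $H^m(D_i)$ will have countable dimension for $m\geq n+i(j-1)$.

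Given $\alpha_{i-1}$, the linear map $\lambda\mapsto v_\lambda\alpha_{i-1}$ goes from $E$ to a space of countable dimension. Its kernel is infinite-dimensional, so it contains a form $\lambda_i$ independent of the earlier ones. Represent $v_{\lambda_i}$ by a closed form $\omega_i$, and put
\[D_i=D_{i-1}\oplus e_iD_{i-1},\qquad |e_i|=j-1,\quad de_i=\omega_i,\]
with the filtration induced from $D_{i-1}$. Taking the coefficient of $e_i$ defines a filtered map $\rho_i\colon D_i\to D_{i-1}$ of degree $1-j$. It fits into a long exact sequence
\[\cdots\to H^m(D_{i-1})\to H^m(D_i)\xrightarrow{\rho_i}H^{m-j+1}(D_{i-1})\xrightarrow{v_{\lambda_i}}H^{m+1}(D_{i-1})\to\cdots.\]
This gives the countability statement for $D_i$, and a class $\alpha_i$ with $\rho_i\alpha_i=\alpha_{i-1}$.

There is a similar sequence for each filtration quotient. By Lemma~\ref{lem:regular} and induction on $i$, the cohomology of $F^sD_{i-1}/F^{s+1}D_{i-1}$ is the quotient of $H^*_c(Y_s,Y_{s-1})$ by $v_{\lambda_1},\dots,v_{\lambda_{i-1}}$, and $v_{\lambda_i}$ is injective on it. Hence $\rho_i$ is zero on the cohomology of the filtration quotients. It therefore takes classes represented in $F^s$ to classes represented in $F^{s+1}$. Consequently
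\[\alpha_0=\rho_1\cdots\rho_{d+1}\alpha_{d+1}=0,\]
a contradiction.
\end{proof}

The next section requires a finite field of coefficients. The rational case of Proposition~\ref{prop:finite} ensures that a suitable one exists.

\begin{Prop}\label{prop:prime}
If $X$ is not aspherical and $L_0X$ is eventually of finite type over $\Z$, then for some prime $p$ the reduced homology $\widetilde H_*(\tX;\F_p)$ is nonzero and finite-dimensional.
\end{Prop}
\begin{proof}
By Proposition~\ref{prop:finite}, the homology of $\tX$ is finite-dimensional over $\Q$ and over every $\F_p$. Suppose that $\tX$ is $\F_p$-acyclic for all $p$. Its reduced integral homology is then a rational vector space, which is nonzero because $\tX$ is not contractible.

It follows that $H_*(\Omega\tX;\Q)=\Sym\mathfrak g$ is finite-dimensional in each degree. Its total dimension is infinite, since otherwise the top corner of the spectral sequence of the path fibration would survive. So $\mathfrak g$ is infinite-dimensional or has a nonzero even part, and $\Sym^r\mathfrak g\neq0$ for all $r$.

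Take $r$ large. Let $U$ be the lowest nonzero homogeneous part of $\Sym^r\mathfrak g$, and let $i\geq r$ be its degree. Then $U$ is a finite-dimensional representation of $\pi$. The map $\psi_2$ preserves the fibres of $L_0X\to X$, so it acts on the spectral sequence
\[E^2_{a,b}=H_a\bigl(X;H_b(\Omega\tX;\Q)\otimes U^*\bigr)\Longrightarrow H_{a+b}(L_0X;U^*).\]
The eigenspace for $2^r$ is a direct summand that vanishes for $b<i$. In position $(0,i)$ it is $(U\otimes U^*)_\pi\neq0$. No differential can hit this group, so $H_i(L_0X;U^*)\neq0$.

As $\pi$ is finitely generated, $U^*$ contains an invariant $\Z[1/m]$-lattice $N$ for some $m$. Since $i$ is large, $H_i(L_0X;N)$ is finitely generated over $\Z[1/m]$, and we have shown that its rank is positive. Thus $H_i(L_0X;N/p)\neq0$ for $p\nmid m$. But $\Omega\tX$ is $\F_p$-acyclic, so this group equals $H_i(X;N/p)$, which vanishes for $i>d$.
\end{proof}

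\section{Comparing the components of the free loop space}
In the two propositions of this section, $\ring=\F_p$ and $H_*(\tX)$ is finite-dimensional. For $g\in\pi$, put
\[L_g\tX=\{\gamma\colon[0,1]\to\tX\mid\gamma(1)=g\gamma(0)\}.\]
This is a covering space of the component of $LX$ given by the conjugacy class of $g$, and $L_1\tX=Y$. Its cohomology is a twisted Hochschild homology of the cochain algebra $A=S^*(\tX)$. We use this description in its Eilenberg--Moore form.

\begin{Prop}\label{prop:twist}
There is a subgroup $\pi'\subset\pi$ of finite index such that $H^*(L_g\tX)\cong H^*(Y)$ as graded vector spaces for all $g\in\pi'$.
\end{Prop}
\begin{proof}
We first show that $A$ has finitely many endomorphisms in the homotopy category of differential graded algebras. Since $H^*(A)$ is simply connected and of finite type, $A$ has a cofibrant model $TW$ that is the tensor algebra on a graded space $W=W^{\geq2}$ of finite type \cite{HL}. The elements of degree greater than $d$, together with a complement to the cocycles in degree $d$, span an acyclic ideal $I\subset TW$. Every endomorphism of $A$ in the homotopy category is represented by an algebra map $TW\to TW/I$. Such a map is determined on $W^{\leq d}$, and both $W^{\leq d}$ and $TW/I$ are finite sets.

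Hence the elements $g$ for which $g^*\colon A\to A$ is the identity in the homotopy category form a subgroup $\pi'$ of finite index.

The space $L_g\tX$ is the homotopy pullback of the diagonal $\Delta\colon\tX\to\tX\times\tX$ and of $(1\times g)\Delta$. Put $B=S^*(\tX\times\tX)$. The Eilenberg--Moore theorem \cite{EM} gives
\[H^*(L_g\tX)\cong\Tor^B(A,A_g),\]
where $A_g$ is the restriction of the $B$-module $A$ along the automorphism $(1\times g)^*$ of $B$. The shuffle map is a map of coalgebras, so there are quasi-isomorphisms of algebras
\[B\longrightarrow(S_*\tX\otimes S_*\tX)^*\longleftarrow A\otimes A,\]
natural in each factor. For $g\in\pi'$, it follows that $(1\times g)^*$ is the identity of $B$ in the homotopy category. Homotopic maps of algebras induce isomorphic restriction functors on derived categories. So $A_g\simeq A$ as $B$-modules, and the result follows.
\end{proof}

\begin{Prop}\label{prop:smith}
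If $\widetilde H_*(\tX)\neq0$, then $H^n(Y)\neq0$ for infinitely many $n$.
\end{Prop}

We deduce this from a localization theorem for the group $G=\Z/p$, acting on $Y$ by rotation of loops. The method is edgewise subdivision, as used in \cite{BHM} and, for Hochschild homology, in \cite{Kal}. Write $H^*_G$ for Borel cohomology, and let $u$ generate $H^2(BG)$.

\begin{Lem}\label{lem:local}
Every element of $H^*_G(Y,Y^G)$ is killed by a power of $u$.
\end{Lem}
\begin{proof}
Let $T_\bullet$ be a finite one-dimensional simplicial set. Evaluation gives a chain map from the normalized direct sum totalization of $S^*(\Map(T_\bullet,\tX))$ to $S^*(\Map(|T_\bullet|,\tX))$, natural in $T_\bullet$. It is a quasi-isomorphism because $\tX$ is simply connected and of finite type over $\ring$ \cite{And,Bou}. This is the convergence theorem that underlies Jones' isomorphism.

Take $T_\bullet$ to be the connected $p$-fold cover of the simplicial circle $S^1_\bullet$, and put $Z^\bullet=\Map(T_\bullet,\tX)$. Then $Z^s=(\tX^{p})^{s+1}$, with $G$ permuting the factors of each block cyclically. Its fixed points form the cosimplicial space $\Map(S^1_\bullet,\tX)$. Hence $S^*(Y,Y^G)$ is equivariantly quasi-isomorphic to the normalized totalization $Q$ of $S^*(Z^\bullet,(Z^\bullet)^G)$.

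Let $Q_s\subset Q$ be the part of simplicial degree at most $s$. The normalization of $H^*(Z^s)$ is
\[H^*(\tX^p)\otimes\widetilde H^*(\tX^p)^{\otimes s},\]
which vanishes below degree $2s$. The same bound holds for the fixed points. So $Q_s/Q_{s-1}$ has no cohomology in total degrees below $s$, and every class of $H^*(G;Q)=H^*_G(Y,Y^G)$ comes from some $H^*(G;Q_s)$.

On the other hand, $Q_s/Q_{s-1}$ is a shift of an equivariant direct summand of $S^*(Z^s,(Z^s)^G)$. This pair is finite-dimensional and the action is free off the subspace, so its Borel cohomology vanishes in high degrees. Therefore $H^*(G;Q_s)$ vanishes in high degrees for each $s$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smith}]
Each $H^n(Y)$ is finite-dimensional. Suppose that the total dimension is finite. The map $\psi_p$ is a homeomorphism from $Y$ onto $Y^G$, so restriction takes the form
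\[\rho\colon H^*_G(Y)\to H^*_G(Y^G)\cong H^*(BG)\otimes H^*(Y).\]
By Lemma~\ref{lem:local}, it becomes bijective after inverting $u$.

The action of $G$ extends to the circle, so it is trivial on $H^*(Y)$. The Serre spectral sequence for $H^*_G(Y)$ thus has $E_2=H^*(BG)\otimes H^*(Y)$. This is a free $\ring[u]$-module of the same finite rank as the abutment. A first nonzero differential would lower the rank, so the spectral sequence collapses.

It follows that $H^*_G(Y)$ is free over $\ring[u]$, so $\rho$ is injective. Its source and target have equal dimensions in each degree, so $\rho$ is bijective and $H^*_G(Y,Y^G)=0$. Then $H^*(Y,Y^G)=0$ as well, since its lowest nonzero group would have nonzero $G$-invariants. Hence $\psi_p^*$ is an automorphism of $H^*(Y)$.

Now let $x\in H^*(\tX)$ be a nonzero class of least positive degree. Then $\tau x$ is nonzero, as it is nonzero on $\Omega\tX$. But $\psi_p^*\tau x=p\,\tau x=0$, a contradiction.
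\end{proof}

\begin{proof}[Proof of Main Theorem]
Triangulate $M$ and take $X=M$.

We begin with (2), where we may assume that $\ring$ is a prime field. Suppose that, for each large $i$, the contractible closed geodesics of index $i$ have bounded length. By Lemma~\ref{lem:morse}, $L_0M$ is eventually of finite type, contradicting Proposition~\ref{prop:finite}. So for infinitely many $i\geq1$ there are arbitrarily long contractible closed geodesics of index $i$. By Bott's theorem, only finitely many iterates of one closed geodesic have index $i$. Hence infinitely many of these geodesics are geometrically distinct.

For (1), suppose that there are finitely many prime closed geodesics. By Bott's theorem, the closed geodesics of any fixed positive index have bounded length. Lemma~\ref{lem:morse} then gives $LM$ a CW model with finitely many $n$-cells for every $n\geq2d$. In particular, Proposition~\ref{prop:prime} provides a prime $p$ for which $\widetilde H_*(\tM;\F_p)$ is nonzero and finite-dimensional. By Propositions~\ref{prop:twist} and~\ref{prop:smith}, there are an integer $n\geq2d$ and a subgroup $\pi'\subset\pi$ of finite index with
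\[H^n(L_h\tM;\F_p)\neq0\quad\text{for all }h\in\pi'.\]
The component of $LM$ covered by $L_h\tM$ must then contain an $n$-cell. So $\pi'$ meets only finitely many conjugacy classes of $\pi$.

Each of the infinitely many nontrivial conjugacy classes of $\pi$ contains a shortest closed geodesic. Hence there is a prime closed geodesic $c$ such that $c^m$ is shortest in its free homotopy class for infinitely many $m$. Let $\ell$ be its length and $g\in\pi$ its class.

We claim that the positive powers of $g$ are pairwise nonconjugate. Suppose that $g^b=wg^aw^{-1}$ with $0<a<b$, and write $m=bt+s$ with $0\leq s<b$. Then $g^m=wg^{at}w^{-1}g^s$ is represented by a loop of length at most $(a/b)m\ell$ plus a constant independent of $m$. For large $m$ this is less than the length $m\ell$ of $c^m$, contrary to the choice of $c$. This proves the claim.

Infinitely many positive powers of $g$ lie in $\pi'$. So $\pi'$ meets infinitely many conjugacy classes, a contradiction.
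\end{proof}

\begin{proof}[Proof of Corollary]
For (1), let $M$ have fundamental group $\pi$. By part (2) of the Main Theorem, it suffices to show that $\dim H^*(\pi;\ring\pi)=1$ whenever $H_*(\tM)$ is finite-dimensional.

Let $C$ be the simplicial chain complex of $\tM$, and let $P\to\ring$ be a free resolution over $\ring\pi$. The compactly supported cochains of $\tM$ are
\[\Hom_{\ring\pi}(C,\ring\pi)\simeq\Hom_{\ring\pi}(P\otimes C,\ring\pi)=\Hom_{\ring\pi}\bigl(P,\Hom_\ring(C,\ring\pi)\bigr).\]
As $H_*(C)$ is finite-dimensional, the map $\ring\pi\otimes C^*\to\Hom_\ring(C,\ring\pi)$ is a quasi-isomorphism. Untwisting the diagonal action shows that its source is equivalent to $\ring\pi\otimes H^*(\tM)$, with trivial action on the second factor. So the compactly supported cohomology of $\tM$ is
\[H^*(\pi;\ring\pi)\otimes H^*(\tM).\]
By Poincar\'e duality it has the same total dimension as $H_*(\tM)$. Hence $\dim H^*(\pi;\ring\pi)=1$.

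For (2), the Main Theorem covers fundamental groups with infinitely many conjugacy classes. For simply connected manifolds, the generic statement is Rademacher's theorem \cite{Rad89}. In the remaining case, some nontrivial $g\in\pi_1M$ has $g^a$ conjugate to $g^b$ for positive integers $a\neq b$. Under this hypothesis, the generic statement is the theorem of Ballmann, Thorbergsson and Ziller \cite{BTZ}.
\end{proof}

\begin{thebibliography}{BHM93}

\bibitem[And72]{And} D.~W. Anderson. A generalization of the Eilenberg--Moore spectral sequence. \emph{Bull. Amer. Math. Soc.} 78 (1972), 784--786.

\bibitem[ABI07]{ABI} L.~L. Avramov, R.-O. Buchweitz and S.~Iyengar. Class and rank of differential modules. \emph{Invent. Math.} 169 (2007), 1--35.

\bibitem[BTZ81]{BTZ} W.~Ballmann, G.~Thorbergsson and W.~Ziller. Closed geodesics and the fundamental group. \emph{Duke Math. J.} 48 (1981), 585--588.

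\bibitem[BH84]{BH} V.~Bangert and N.~Hingston. Closed geodesics on manifolds with infinite abelian fundamental group. \emph{J. Differential Geom.} 19 (1984), 277--282.

\bibitem[BG85]{BiG} R.~Bieri and J.~R.~J. Groves. Tensor powers of modules over finitely generated abelian groups. \emph{J. Algebra} 97 (1985), 68--78.

\bibitem[BHM93]{BHM} M.~B\"okstedt, W.~C. Hsiang and I.~Madsen. The cyclotomic trace and algebraic $K$-theory of spaces. \emph{Invent. Math.} 111 (1993), 465--539.

\bibitem[BS73]{BS} A.~Borel and J.-P. Serre. Corners and arithmetic groups. \emph{Comment. Math. Helv.} 48 (1973), 436--491.

\bibitem[Bot56]{Bott} R.~Bott. On the iteration of closed geodesics and the Sturm intersection theory. \emph{Comm. Pure Appl. Math.} 9 (1956), 171--206.

\bibitem[Bou87]{Bou} A.~K. Bousfield. On the homology spectral sequence of a cosimplicial space. \emph{Amer. J. Math.} 109 (1987), 361--394.

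\bibitem[BG84]{BrG} K.~S. Brown and R.~Geoghegan. An infinite-dimensional torsion-free $FP_\infty$ group. \emph{Invent. Math.} 77 (1984), 367--381.

\bibitem[CDZ26]{CDZ} Z.~Chen, S.~Deng and H.~Zhang. Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces. arXiv:2610.21054.

\bibitem[CM24]{CM} G.~Contreras and M.~Mazzucchelli. Closed geodesics and the first Betti number. arXiv:2407.02995.

\bibitem[EM66]{EM} S.~Eilenberg and J.~C. Moore. Homology and fibrations I. \emph{Comment. Math. Helv.} 40 (1966), 199--236.

\bibitem[FHT01]{FHT} Y.~F\'elix, S.~Halperin and J.-C. Thomas. \emph{Rational homotopy theory}. Springer, 2001.

\bibitem[GM69]{GM} D.~Gromoll and W.~Meyer. Periodic geodesics on compact Riemannian manifolds. \emph{J. Differential Geom.} 3 (1969), 493--510.

\bibitem[HL88]{HL} S.~Halperin and J.-M. Lemaire. Notions of category in differential algebra. In \emph{Lecture Notes in Math.} 1318, Springer, 1988, 138--154.

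\bibitem[Jon87]{Jones} J.~D.~S. Jones. Cyclic homology and equivariant homology. \emph{Invent. Math.} 87 (1987), 403--423.

\bibitem[JM14]{JM} J.~D.~S. Jones and J.~McCleary. String homology, and closed geodesics on manifolds which are elliptic spaces. arXiv:1409.8643.

\bibitem[Kal08]{Kal} D.~Kaledin. Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie. \emph{Pure Appl. Math. Q.} 4 (2008), 785--875.

\bibitem[Mil63]{Milnor} J.~Milnor. \emph{Morse theory}. Princeton University Press, 1963.

\bibitem[MM65]{MM} J.~Milnor and J.~C. Moore. On the structure of Hopf algebras. \emph{Ann. of Math.} 81 (1965), 211--264.

\bibitem[Nab96]{Nab} A.~Nabutovsky. Fundamental group and contractible closed geodesics. \emph{Comm. Pure Appl. Math.} 49 (1996), 1257--1270.

\bibitem[Ope26]{OAI} OpenAI. Infinitely many closed geodesic images on every Riemannian sphere. Preprint, September 2026, \url{github.com/openai/math}.

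\bibitem[Osi10]{Osin} D.~Osin. Small cancellations over relatively hyperbolic groups and embedding theorems. \emph{Ann. of Math.} 172 (2010), 1--39.

\bibitem[Rad89]{Rad89} H.-B. Rademacher. On the average indices of closed geodesics. \emph{J. Differential Geom.} 29 (1989), 65--83.

\bibitem[Rad04]{Rad04} H.-B. Rademacher. Nonreversible Finsler metrics of positive flag curvature. In \emph{A sampler of Riemann--Finsler geometry}, MSRI Publ. 50, 2004, 261--302.

\bibitem[RT22]{RT} H.-B. Rademacher and I.~A. Taimanov. The second closed geodesic, the fundamental group, and generic Finsler metrics. \emph{Math. Z.} 302 (2022); arXiv:2011.01909.

\bibitem[SZ23]{SZ} E.~Shelukhin and J.~Zhang. Remark on non-contractible closed geodesics and homotopy groups. arXiv:2307.13877.

\bibitem[Tai85]{Tai} I.~A. Taimanov. Closed geodesics on non-simply-connected manifolds. \emph{Russian Math. Surveys} 40:6 (1985), 143--144.

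\bibitem[Ung16]{Ung} M.~Ungheretti. Free loop space and the cyclic bar construction. arXiv preprint, 2016.

\bibitem[VS76]{VS} M.~Vigu\'e-Poirrier and D.~Sullivan. The homology theory of the closed geodesic problem. \emph{J. Differential Geom.} 11 (1976), 633--644.

\bibitem[Zil83]{Ziller} W.~Ziller. Geometry of the Katok examples. \emph{Ergodic Theory Dynam. Systems} 3 (1983), 135--157.

\end{thebibliography}
\end{document}
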